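\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\partial_x}
\newcommand{\dy}{\partial_y}
\newcommand{\dt}{\partial_t}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\X}{\mathcal X}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Unconditional uniqueness for KP-I]{Unconditional uniqueness for the KP-I equation, and its failure in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the KP-I equation on the plane is unconditionally globally well-posed in $H^{s,0}$ for $s>1/16$. Unconditional uniqueness was known for $s>3/4$. The proof combines an operator-valued gauge transformation with an iterated refinement of Strichartz and trilinear estimates on short time intervals. Some positive regularity is necessary: for small $s\ge0$, and in particular in $L^2$, infinitely many solutions in $C(\R;H^{s,0})$ start from the zero datum.
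\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the first Kadomtsev--Petviashvili equation (KP-I)
\begin{equation}\label{KP}
\dt u+\dx^3u-3\dx^{-1}\dy^2u=3\dx(u^2),\qquad u|_{t=0}=u_0,
\end{equation}
for a real-valued function $u=u(t,x,y)$, $(x,y)\in\R^2$. The datum belongs to the anisotropic Sobolev space $H^{s,0}$, with norm $\|\jb{\xi}^s\widehat{u_0}(\xi,\eta)\|_{L^2}$. The equation describes long, weakly transverse waves under strong surface tension \cite{KP}, and it has a Lax pair \cite{Dr,Ma}. The other usual normalizations are obtained by rescaling $y$ and $u$.

The companion equation KP-II can be solved in $L^2$ by iteration \cite{Bo}. In contrast, KP-I is quasilinear: its flow map is not $C^2$ in any Sobolev space \cite{MST1}, and it is not uniformly continuous on bounded subsets of the energy space \cite{KT2}. Global well-posedness was obtained in the second energy space in \cite{MST2,Ke}, and in the energy space by Ionescu, Kenig and Tataru \cite{IKT}. Local well-posedness in $H^{s,0}$ was proved for $s\ge1$ in \cite{GPW}, and for $s>\frac12$ by Guo \cite{G} and by Kinoshita, Sanwal and Schippa \cite{KSS}. At low regularity, these works give uniqueness among limits of smooth solutions, or in a short-time Fourier restriction space.

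We ask when uniqueness holds without any such condition. Let $S(t)$ be the Fourier multiplier $e^{it\omega}$, where $\omega=\xi^3+3\eta^2/\xi$. A \emph{solution} on $[0,T]$ is a real function $u\in L^\infty([0,T];L^2)$ such that, for all $t$,
\begin{equation}\label{duh}
u(t)=S(t)u_0+\J(u^2)(t),\qquad \J F(t):=3\int_0^tS(t-t')\dx F(t')\,dt'.
\end{equation}
The integral makes sense on the Fourier side because $u^2\in L^\infty_tL^1$. The question is therefore meaningful for every $s\ge0$.

This notion of \emph{unconditional uniqueness} is due to Kato \cite{Ka}. For KdV it holds in $L^2$ \cite{Zh}. For the Benjamin--Ono equation, Mosincat and Pilod \cite{MP} proved it for $s>3-\sqrt{33/4}$, improving on Kishimoto \cite{Ki}. For KP-I, the best result we know of is that of Guo and Molinet \cite{GM}, who proved unconditional local well-posedness in $H^{s,0}$ for $s>\frac34$. Our main theorem lowers this exponent.

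\begin{theorem}\label{thm1}
Let $s>\frac1{16}$ and let $u_0\in H^{s,0}$ be real. Then \eqref{KP} has a solution $u\in C(\R;H^{s,0})$, which depends continuously on $u_0$, uniformly on bounded time intervals. For every $T>0$, it is the only solution in $L^\infty([0,T];H^{s,0})$.
\end{theorem}

The analogy with KdV suggests that the same should hold in $L^2$. It does not. Write $\X=\{\dx\phi:\phi\in H^\infty(\R^2;\R)\}$.

\begin{theorem}\label{thm2}
There is $s_0>0$ such that every $u_0\in\X$, for instance $u_0=0$, is the datum of infinitely many solutions in $C(\R;H^{s_0,0})\subset C(\R;L^2)$.
\end{theorem}

\begin{remark}
The threshold for unconditional uniqueness thus lies in $(0,\frac1{16}]$. We do not determine it. We have not optimized $s_0$, and we do not claim that $\frac1{16}$ is sharp. Similarly, every solution in $L^\infty_tH^{s,0}$ conserves the $L^2$ norm when $s>\frac1{16}$, and some do not when $s\le s_0$.
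\end{remark}

\begin{remark}
Radu \cite{Ra} has constructed non-unique \emph{singular} solutions of KP equations; see \cite{Ch,GMPR} for other dispersive models. That line of work deals with rough solutions whose nonlinearity is given a generalized meaning. In Theorem~\ref{thm2}, $u^2$ is an ordinary product and belongs to $C_tL^1$.
\end{remark}

Let us outline the proofs. Theorem~\ref{thm1} is built on the strategy of \cite{MP}, which has two parts. A gauge transformation removes the worst low-high interaction; the high frequencies are then recovered from the gauge variable and the low ones from Duhamel's formula, as in \cite{Ki}. Refined Strichartz estimates, in the sense of Koch and Tzvetkov \cite{KT1}, supply space-time information that is valid for every solution.

For KP-I we replace Tao's unimodular factor $e^{-iF}$ \cite{Ta} by the unitary propagator $U(y)$ of $i\dy\psi=(-\dx^2+u)\psi$. The gauge variable attached to a perturbation $f$ of $u$ is the operator
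\[
\Gamma f=\int_\R U(y)^*f(\cdot,y)U(y)\,dy .
\]
Along the linearized flow it evolves by unitary conjugation; this is the classical squared eigenfunction identity. We estimate $\Gamma$ using only $\|u\|_{L^2}$, by means of interaction Morawetz identities of the type introduced in \cite{CGT,PV}. Hilbert--Schmidt density bounds for more regular potentials can be found in \cite{HH}. The outcome is a reference flow $\Phi_t$ which is Lipschitz in $H^{-1,0}$.

We then show that the frequency $N$ part of an arbitrary solution behaves like a free wave on time intervals of length $N^{-1}$. The refined Strichartz argument gives length $N^{-2}$. We improve this repeatedly with the trilinear estimate of \cite{IKT}, whose use on short intervals for the uniqueness problem comes from \cite{GM}. The iteration succeeds when a quadratic polynomial with discriminant $1-16s$ has no real root. It follows that a solution departs from $\Phi$ by $o(\tau)$ in $H^{-1,0}$ during a time $\tau$. These errors are summed as in Bressan's uniqueness argument for conservation laws \cite{Br}.

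Theorem~\ref{thm2} is proved by convex integration \cite{DS}, with intermittency and a temporal corrector as in \cite{BV}. It exploits the waves of frequency $(N,N^2)$, whose group velocity has size $N$ instead of $N^2$.

Section~\ref{s2} collects the basic estimates and defines the gauge transformation. Section~\ref{s3} constructs the reference flow, and Section~\ref{s4} contains the refined estimates. The two theorems are proved in Sections~\ref{s5} and~\ref{s6}.

\section{Prerequisites}\label{s2}

\subsection{Notation}
Put $\A=\dx^3-3\dx^{-1}\dy^2$, so that $S(t)=e^{-t\A}$. Dyadic numbers belong to $\{1,2,4,\dots\}$. The operators $P_N$ form a smooth Littlewood--Paley decomposition in $x$. For $N\ge2$ the symbol is supported in $N/2\le|\xi|\le2N$. The symbol of $P_1$ is supported in $|\xi|\le2$ and equals $1$ on $[-1,1]$. A bound by $N^{a+}$ means a bound by $C_\theta N^{a+\theta}$ for every $\theta>0$.

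We write $T_hf(x)=f(x+h)$ and $\Delta_h=T_h-1$. For an operator $K$ on $L^2(\R)$ we set $K^h=T_hKT_{-h}$. Inner products are linear in the first entry. The symmetry
\begin{equation}\label{scal}
u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)
\end{equation}
of \eqref{KP} multiplies the $L^2$ norm by $\lambda^{1/2}$.

\subsection{Smooth solutions}

\begin{lemma}\label{smooth}
For $u_0\in\X$ there is a solution with $u\in C^1(\R;H^\infty)$ and $\dx^{-1}u\in C(\R;H^\infty)$. It conserves the $L^2$ norm. For $|t|\le T$, the norm $\|(u,u_y)(t)\|_{H^{j,0}}$ is bounded in terms of $T$, $j$ and a Sobolev norm of $\dx^{-1}u_0$.
\end{lemma}

\begin{proof}
A global solution with the last two properties is given by \cite[Theorem 1.1(a)]{IKT}. By the local theory in $H^k$ \cite{IN}, it remains to bound $e=\sum_{j\le J}\|\dx^j\dy^ku\|_{L^2}^2$ a priori, for $k\ge2$ and $J\ge1$. We use induction on $k$.

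In the energy identity, the terms $\dx^{j+1}(u\,\dy^ku)$ contribute $O(e)$ after an integration by parts. In the remaining products, both factors have fewer than $k$ derivatives in $y$, and one of them has at most $J$ derivatives in $x$. We put that factor in $L^\infty_yL^2_x$ and the other in $L^2_yL^\infty_x$. Thus $e'\lesssim1+e$. The assertions on $\dx^{-1}u$ and $\dt u$ then follow from \eqref{duh}.
\end{proof}

We call these solutions \emph{smooth}. By the usual $L^2$ energy estimate for differences, they are unique and depend on their data in a Lipschitz way in $L^2$, with a constant controlled by $\|u_x\|_{L^1_tL^\infty}$.

\subsection{Strichartz and trilinear estimates}
We use the estimates (see \cite{Sa} and \cite[Section 2]{GM})
\begin{equation}\label{str}
\|S(t)\phi\|_{L^4(\R^3)}\lesssim\|\phi\|_{L^2},\qquad
\|S(t)P_N\phi\|_{L^p_tL^\infty}\lesssim N^{\frac32-\frac3p}\|\phi\|_{L^2}\quad(2<p<4).
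\end{equation}
By duality, for $|I|\le1$,
\begin{equation}\label{dual}
\Big\|\int_IS(-t)P_NF\,dt\Big\|_{L^2}\lesssim|I|^{\frac12}N^{0+}\|F\|_{L^\infty_tL^1}.
\end{equation}
For a right-continuous $v:I\to L^2$, let
\[
\|v\|_{Y(I)}=\sup_I\|v(t)\|_{L^2}+\sup_{t_0<\dots<t_n}\Big(\sum_k\|S(-t_k)v(t_k)-S(-t_{k-1})v(t_{k-1})\|_{L^2}^2\Big)^{\frac12}.
\]
This is the $V^2$ norm adapted to $S$. It is subadditive under subdivision of $I$. Extend $v$ by zero outside $I$. We recall from \cite[Section 2]{HHK} the following facts about $V^2$ and the atomic spaces $U^p$.
\begin{itemize}
\item The bounds \eqref{str} hold for $v$, with $\|v\|_{Y(I)}$ on the right.
\item Bilinear $L^2$ bounds for free waves extend to $U^2$, and the $L^4$ bound extends to $U^4$.
\item For $m\ge1$ one can write $v=v'+v''$ with $m^{-1}\|v'\|_{U^2}+e^m\|v''\|_{U^4}\lesssim\|v\|_{Y(I)}$.
\item Smooth cutoffs in the modulation $|\tau-\omega|$ are bounded on $V^2$. The part of $v$ with modulation $\gtrsim L$ has $L^2(\R^3)$ norm $\lesssim L^{-1/2}\|v\|_{Y(I)}$.
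\end{itemize}
We also need the trilinear estimate of \cite{IKT}, in the form given in \cite[Section 4]{GM}. If $f_j$ has space-time Fourier support in $|\xi|\sim N_j$, $|\tau-\omega|\lesssim L_j$, where $L_j\ge1$, then
\begin{equation}\label{ikt}
\Big|\int_{\R^3}f_1f_2f_3\Big|\lesssim\prod_{j=1}^3(L_j/N_j)^{\frac12}\|f_j\|_{L^2}.
\end{equation}

\begin{lemma}\label{tri}
Let $|I|\le1$, and let $v_j$ have $x$-frequencies in the support of the symbol of $P_{N_j}$, $j=1,2,3$. Put $N=\max N_j$, $M=\min N_j$ and $\mathcal T=|\int_{I\times\R^2}v_1v_2v_3|$. Then, with $Y=Y(I)$,
\begin{align}
\mathcal T&\lesssim|I|^{\frac12}N_3^{0+}\|v_1\|_{L^\infty L^2}\|v_2\|_{L^\infty L^2}\|v_3\|_Y,\label{Ta}\\
\mathcal T&\lesssim|I|^{\frac12}M^{\frac12}N^{-\frac12+}\|v_1\|_Y\|v_2\|_{L^\infty L^2}\|v_3\|_Y&&\text{if }N_1=M,\label{Tb}\\
\mathcal T&\lesssim M^{-\frac12}N^{-1+}\|v_1\|_Y\|v_2\|_Y\|v_3\|_Y&&\text{if }|I|\le N^{-1}.\label{Tc}
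\end{align}
\end{lemma}

\begin{proof}
We may assume that the two largest frequencies are comparable. The bound \eqref{Ta} follows from \eqref{str} with $p$ close to $2$.

For \eqref{Tb} it suffices to show that $\|v_1v_3\|_{L^2}\lesssim M^{1/2}N^{-1/2+}\|v_1\|_Y\|v_3\|_Y$. If $M\sim N$, this follows from the $L^4$ bound. Let $M\ll N$, and consider free waves with frequencies $(\xi_1,\eta_1)$ and $(\xi_3,\eta_3)$ of fixed sum $(\xi,\eta)$. With $p=\xi_1\xi_3/\xi$ and $c=\eta_1/\xi_1-\eta_3/\xi_3$,
\[
\omega(\xi_1,\eta_1)+\omega(\xi_3,\eta_3)-\omega(\xi,\eta)=3p(c^2-\xi^2).
\]
The $\eta_1$-derivative of this function is $6c$. On a level set, $c^2=\xi^2(p+\lambda)/p$ for a constant $\lambda$. The map $\xi_1\mapsto p$ is bi-Lipschitz. Hence the delta measure of a level set has mass
\[
\lesssim N^{-1}\int_{|p|\lesssim M}\Big|\frac p{p+\lambda}\Big|^{\frac12}dp\lesssim\frac MN.
\]
Cauchy--Schwarz gives the bilinear bound $(M/N)^{1/2}$ for free waves. The decomposition $v'+v''$ with $m\sim\log N$ transfers it to $Y$.

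If $M=1$, then \eqref{Tc} follows from \eqref{Tb}. Otherwise we apply \eqref{ikt} to the $O(\log^3N)$ dyadic pieces with all modulations at most $N^3$. In the remaining terms one factor has modulation $\gtrsim N^3$, and H\"older's inequality in $L^2\times L^4\times L^4$ gives the bound $N^{-3/2}$.
\end{proof}

\subsection{Gauge transformation}
For real $u\in H^\infty(\R^2)$, let $U(y)$ be the propagator defined by
\[
i\dy U=HU,\qquad H=-\dx^2+u(\cdot,y),\qquad U(0)=1.
\]
It is unitary on $L^2(\R)$ and preserves $H^\infty(\R)$. Let $\mathcal D$ be the set of functions $\dx v$, where $v\in H^\infty(\R^2)$ vanishes for large $|y|$. For $f\in\mathcal D$ we define
\[
\Gamma_uf=\int_\R U(y)^*f(\cdot,y)U(y)\,dy,
\]
where $f(\cdot,y)$ acts by multiplication.

Now let $u$ be a smooth solution, and write $U_t$ for the propagator of $u(t)$. Equation \eqref{KP} is the identity $\dt H=[P,H]+i\dy P$, where
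\[
P=-4\dx^3+6u\dx+3u_x-3i\dx^{-1}u_y
\]
is skew-symmetric. Let $V(t)$ solve $\dt V=P|_{y=0}V$ with $V(0)=1$. By the energy method, $V(t)$ is unitary and preserves $H^\infty(\R)$. The same method solves the adjoint linearized equation
\begin{equation}\label{adj}
\dt v+\A v=6u\,\dx v
\end{equation}
in $C(\R;H^\infty)$, in the Duhamel sense, for any $H^\infty$ datum at any time.

\begin{lemma}\label{lax}
Let $u$ be a smooth solution and $0\le t\le1$.

\textup{(i)} After a suitable translation of $u$ in $y$, we have $\|V(t)^h-V(t)\|\le|h|$ for all such $t$ and all $h$.

\textup{(ii)} If $v\in C([0,1];H^\infty)$ solves \eqref{adj} and $\chi\in C_c^\infty(\R_y)$, then, in operator norm,
\[
\big\|V(t)^*\Gamma_{u(t)}(\chi v_x(t))V(t)-\Gamma_{u(0)}(\chi v_x(0))\big\|\lesssim\|\chi'\|_{H^1}\|v\|_{L^\infty_tH^2}.
\]
\end{lemma}

\begin{proof}
(i) The function $\beta(y)=\|u(\cdot,\cdot,y)\|_{H^1_tH^3_x}+\|\dx^{-1}u_y(\cdot,\cdot,y)\|_{L^2_tH^2_x}$ is square integrable. We may therefore assume that $\beta(0)$ is as small as we like. It controls $\|(u,u_x)|_{y=0}\|_{L^2_xL^\infty_t}$.

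Let $\psi=V(t)\alpha$ with $\|\alpha\|_{L^2}=1$. The Airy smoothing estimate $\|\dx e^{-4t\dx^3}\alpha\|_{L^\infty_xL^2_t}\lesssim1$ of \cite{KPV} and Duhamel's formula give
\[
\|\psi_x\|_{L^\infty_xL^2_t}\lesssim1+\beta(0)\|\psi_x\|_{L^\infty_xL^2_t}.
\]
So this norm is $O(1)$, and $\|(P^h-P)\psi\|_{L^1_tL^2_x}\lesssim\beta(0)|h|$. Duhamel's formula for $V^h-V$ gives (i).

(ii) Let $\alpha_1,\alpha_2\in H^\infty(\R)$ be unit vectors in $L^2$, and put $\psi_j=U_t(y)V(t)\alpha_j$. The function $\dt\psi_j-P\psi_j$ solves the Schr\"odinger equation in $y$ and vanishes at $y=0$. Hence it vanishes identically. For $g=\psi_1\bar\psi_2$ and $k=i(\bar\psi_2\dx\psi_1-\psi_1\dx\bar\psi_2)$, substitution of the two equations gives
\[
g_y=k_x,\qquad g_t+g_{xxx}-3k_y=6ug_x .
\]
Also $w=v_x$ satisfies $w_t+w_{xxx}-3v_{yy}=6(uw)_x$. Therefore
\[
\frac d{dt}\iint\chi wg=3\iint\chi(v_{yy}g-vg_{yy})=-3\iint(2\chi'v_y+\chi''v)g .
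\]
The integral on the left equals $\jb{V^*\Gamma_u(\chi w)V\alpha_1,\alpha_2}$, and $\|g\|_{L^\infty_yL^1_x}\le1$. This proves (ii).
\end{proof}

\section{Estimates for the gauge transformation}\label{s3}

This section is devoted to the following result.

\begin{proposition}\label{lip}
For $K,T>0$ there is $C$ such that any smooth solutions $u,u^\dagger$ with $L^2$ norms at most $K$ satisfy, for $|t|\le T$,
\begin{align}
\|u(t)-u^\dagger(t)\|_{H^{-1,0}}&\le C\|u(0)-u^\dagger(0)\|_{H^{-1,0}},\label{lip1}\\
\|u(t)\|_{H^{1,0}}&\le C\|u(0)\|_{H^{1,0}}.\label{lip2}
\end{align}
\end{proposition}

In this section, a \emph{potential} is a real function in $H^\infty(\R^2)$ with $L^2$ norm at most $\eps$, where $\eps$ is a small absolute constant. Implicit constants do not depend on $\eps$.

\subsection{First step: Morawetz estimates}
Here $y$ is the evolution variable. It ranges over a compact interval $I$, on which no constant will depend, and we often omit it from the notation. We write $\|\cdot\|_p$ for the norm of $L^p(\R_x\times I)$, also for Hilbert space valued functions. For $0<\ell\le1$ put
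\[
[g]_\ell^2=\ell^{-2}\int_0^\ell\|\Delta_hg\|_2^2\,dh,\qquad[g]=[g]_1,\qquad
\|f\|_{(\ell)}^2=\ell\|f\|_2^2+\ell^{-1}\|\dx^{-1}f\|_2^2 .
\]
The Fourier weight of $[g]_\ell^2$ is comparable to $\ell\xi^2/(1+\ell^2\xi^2)$. Hence
\[
|\jb{f,g}|\lesssim\|f\|_{(\ell)}[g]_\ell,\qquad\sup_{|h|\le1}\|\Delta_hg\|_2\lesssim[g]\sim\|g_x\|_{H^{-1,0}}.
\]

Let $u_1,u_2$ be potentials and $H_j=-\dx^2+u_j$. We study operators $q(y)$ with kernels in $C^1(I;H^\infty(\R^2))$ that satisfy
\begin{equation}\label{vn}
i\dy q=H_1q-qH_2+F.
\end{equation}
Put $Q(x,z)=q(x,x+z)$, and write the kernel of $F$ in the same coordinates. Then \eqref{vn} becomes
\begin{equation}\label{Q}
i\dy Q+\dx^2Q-2\dx\partial_zQ=WQ+F,\qquad W=u_1(x)-u_2(x+z).
\end{equation}

\begin{lemma}\label{mor}
Let $Q\in C^1(I;H^\infty(\R^2))$ be a Hilbert space valued solution of \eqref{Q}. Let $J$ be a half-line with endpoint $z_0$, and let $\jb{\cdot,\cdot}_J$ be the inner product over $x\in\R$, $y\in I$, $z\in J$. Then
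\[
[Q(\cdot,z_0)]^2\lesssim\sum_{y\in\partial I}\|Q(y)\|_{L^2_{x,z}}^2+\int_0^1|\jb{(\Delta_hW)T_hQ,Q}_J|\,dh+\int_{-1}^1|\jb{F,T_hQ}_J|\,dh .
\]
\end{lemma}

\begin{proof}
The operator $B=-i\int_0^1(1-h)(T_h-T_{-h})\,dh$ is bounded and self-adjoint. The symbol of $-i\dx B$ is $\int_0^1|e^{ih\xi}-1|^2dh$. Differentiate $\int_J\jb{BQ,Q}_{L^2_x}dz$ in $y$ and integrate over $I$. The term $\dx^2Q$ contributes nothing. The term $\dx\partial_zQ$ gives an exact $z$-derivative, with integral $\pm2[Q(\cdot,z_0)]^2$. Since $[T_h,W]=(\Delta_hW)T_h$, the terms $WQ$ and $F$ are bounded by the two integrals above.
\end{proof}

Let $\phi(x)=q(x,\cdot)\in L^2(\R)$ be the rows of $q$, and let $\phi^*$ be the rows of $q^*$. We regard $\alpha\otimes\bar\beta$ as a rank one operator, and denote its Hilbert--Schmidt norm by $|\cdot|$. For every bounded operator $B$,
\begin{equation}\label{rank}
|\jb{B\alpha,\beta}-\jb{B\alpha',\beta'}|\le\sqrt2\,\|B\|\,|\alpha\otimes\bar\beta-\alpha'\otimes\bar\beta'|.
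\end{equation}
Indeed, the last difference has rank at most two, so its trace norm is at most $\sqrt2$ times its Hilbert--Schmidt norm. Define
\[
X=\sup_I\|q\|_\HS,\qquad Z_\ell=\sup_z[Q(\cdot,z)]_\ell,\qquad
G^2=\sup_z\big([\phi\otimes T_z\bar\phi]+[\phi^*\otimes T_z\bar\phi^*]\big).
\]
These quantities are finite, and they are the same for $q$ and $q^*$.

\begin{lemma}\label{stat}
Assume $X,G\le1$. Let $\rho=|\phi|^2$, $\mu=\int_0^1T_h\rho\,dh$ and $\nu=\int_{z_0}^{z_0+1}|Q|^2dz$. Then, uniformly in $z_0$ and for every function $g$,
\[
\|\mu\|_4+\|\mu\|_\infty\lesssim1,\qquad\|\rho g\|_2\lesssim\|g\|_4+\|g\|_\infty,\qquad\|\nu\|_2\lesssim1 .
\]
\end{lemma}

\begin{proof}
Apply \eqref{rank} with $B$ the multiplication by a sign. This shows that
\[
g_h(x):=\int\big||q(x+h,x')|^2-|q(x,x')|^2\big|\,dx'
\]
satisfies $\|g_h\|_2\lesssim1$ for $|h|\le1$. The same holds for the function $g_h^*$ formed from $q^*$. In particular $\|\rho-\mu\|_2+\|\mu_x\|_2\lesssim1$. We also have $\mu\le1$, $\|\mu\|_{L^1_x}\le1$ and $\|\mu\|_{L^4_x}^4\lesssim\|\mu\|_{L^1_x}^2\|\mu_x\|_{L^2_x}^2$. The first two bounds follow.

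For the third, put
\[
\sigma(x,x')=\int_0^1\!\!\int_0^1|q(x+h,x'+z_0+h')|^2\,dh\,dh'.
\]
Then $|\sigma(x,x)-\nu(x)|\le\int_0^1g_h(x)\,dh$. Moreover $\int|\dx\sigma|\,dx'\le g_1(x)$ and $\int|\partial_{x'}\sigma|\,dx\le g_1^*(x'+z_0)$. Join $(x,x)$ to $(x',x')$ through $(x,x')$. For every bounded interval $J$ we get
\[
\frac1{|J|^2}\iint_{J\times J}|\sigma(x,x)-\sigma(x',x')|\,dx\,dx'\le\frac1{|J|}\int_J(g_1+T_{z_0}g_1^*).
\]
So, for each $y$, the sharp maximal function of $\sigma(x,x)\in L^1_x\cap L^\infty_x$ is bounded by the Hardy--Littlewood maximal function of $g_1+T_{z_0}g_1^*$. The $L^2$ norm of a function in $L^2$ is controlled by that of its sharp maximal function \cite{FS}. Integration in $y$ finishes the proof.
\end{proof}

\begin{lemma}\label{core}
Let $q$ solve \eqref{vn}. Fix $y_0\in I$ and $0<\ell\le1$, and put
\[
D=\|q(y_0)\|_\HS+\int_\R\|F(\cdot,z)\|_{(\ell)}\,dz .
\]
Then $\Lambda:=X+G+Z_1+Z_\ell\lesssim D$. If $F$ vanishes on one side of $z=z_0$, then
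\begin{equation}\label{side}
[Q(\cdot,z_0)]^2\lesssim\sum_{y\in\partial I}\|q(y)\|_\HS^2+\eps D^2 .
\end{equation}
If $q'$ is a second such operator, with its own potentials, source, $y_0$ and $\ell$, then
\begin{equation}\label{prod}
[\jb{\phi,\phi'}]\lesssim DD'.
\end{equation}
\end{lemma}

\begin{proof}
The operator $q^*$ solves an equation of the same form with the same $D$. The energy identity gives
\begin{equation}\label{c1}
X^2\lesssim D^2+DZ_\ell .
\end{equation}

\emph{Traces.} Apply Lemma~\ref{mor} to $Q$. The source term is $O(DZ_\ell)$. The contribution of $u_1$ is $\iint(\Delta_hu_1)R_h$, where
\[
R_h(x)=\jb{B_x\phi(x+h),\phi(x)},\qquad B_x=\mathbf 1_{x+J}T_h .
\]
It is at most $\eps\|\Delta_hR_h\|_2$. In $\Delta_hR_h$, the increment of the two vectors is $O(G^2)$ in $L^2$, by \eqref{rank}. The increment of $B_x$ contributes at most $\int_{z_0}^{z_0+1}|T_hQ||Q|\,dz$, which is $O(\Lambda^2)$ in $L^2$ by Lemma~\ref{stat}. The contribution of $u_2$ is treated in the same way, using $q^*$. Thus
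\begin{equation}\label{c2}
[Q(\cdot,z_0)]^2\lesssim\sum_{y\in\partial I}\|q(y)\|_\HS^2+\eps\Lambda^2+DZ_\ell,
\end{equation}
and the last term is absent if $F$ vanishes for $z\in J$.

\emph{Tensor products.} We claim that, for every $z_0$,
\begin{equation}\label{c3}
[\phi\otimes T_{z_0}\bar\phi']^2\lesssim X^2X'^2+\eps\Lambda^2\Lambda'^2+D\Lambda\Lambda'^2+D'\Lambda'\Lambda^2 .
\end{equation}
By homogeneity, assume $\Lambda=\Lambda'=1$. Let $U_2$ be the propagator of $u_2$. The rows of $qU_2$ solve the Schr\"odinger equation with potential $u_1$, and their sources are the rows of $FU_2$. Do the same for $q'$, and form the tensor product of the row at $x$ with the conjugate of the primed row at $x+z$. It solves \eqref{Q} with $W=u_1(x)-u_1'(x+z)$. We apply Lemma~\ref{mor} with $J=(z_0,\infty)$. The unitary factors cancel in all the resulting norms and inner products.

Put
\[
\rho_h=\jb{T_h\phi,\phi},\qquad\rho_h'=\jb{T_h\phi',\phi'},\qquad\Psi_h(x)=\int_{x+z_0}^\infty\overline{\rho_h'} .
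\]
Then $|\Psi_h|\le1$ and $|\rho_h|\le\rho+T_h\rho$, and $[\rho_h]\lesssim1$ by \eqref{rank}. For $0\le h\le1$, $|\Delta_h\Psi_h|$ is bounded by a sum of two translates of $\mu'$. By Lemma~\ref{stat}, the contribution of $u_1$ is
\[
\Big|\iint(\Delta_hu_1)\rho_h\Psi_h\Big|\le\eps\big(\|\Delta_h\rho_h\|_2+\|\rho_h\Delta_h\Psi_h\|_2\big)\lesssim\eps .
\]

The contribution of $F$ is $\iiint F(x,z)\overline{Q_{z,h}(x)\Psi_h(x)}$, where $Q_{z,h}(x)=Q(x+h,z-h)$. Its integral over $h$ is $O(D)$, provided that
\begin{equation}\label{c4}
\int_{-1}^1[Q_{z,h}\Psi_h]_\ell^2\,dh\lesssim1\qquad\text{for all }z.
\end{equation}
For $0<k\le\ell$, write $\Delta_k(Q_{z,h}\Psi_h)=(\Delta_kQ_{z,h})T_k\Psi_h+Q_{z,h}\Delta_k\Psi_h$. The first term is controlled by $Z_\ell$. For the second, Cauchy--Schwarz gives
\[
|\Delta_k\Psi_h(x)|^2\lesssim\ell\int_{|x'-x-z_0|\le2}\rho'(x')^2\,dx' .
\]
Its contribution to \eqref{c4} is therefore $\lesssim\|\rho'\kappa^{1/2}\|_2^2$, where
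\[
\kappa(x')=\int_{|x'-x-z_0|\le3}\int_{|z'-z|\le1}|Q(x,z')|^2\,dz'\,dx .
\]
We have $\kappa\le1$, and $\|\kappa\|_2\lesssim1$ by the third bound of Lemma~\ref{stat}. The second bound of that lemma now gives \eqref{c4}. The contributions of $u_1'$ and $F'$ are symmetric, with a primitive of $\rho_h$ in place of $\Psi_h$. This proves \eqref{c3}.

\emph{Conclusion.} Use \eqref{c1}, \eqref{c2}, and \eqref{c3} for the pairs $(q,q)$ and $(q^*,q^*)$. We obtain
\[
(X+G+Z_1)^4\lesssim D^4+D\Lambda^3+\eps\Lambda^4 .
\]
If $\ell=1$, this gives $\Lambda\lesssim D$. For general $\ell$, apply that case to $\ell q(\ell x,\ell x',\ell^2y)$. The rescaled potentials have norm at most $\ell^{1/2}\eps$, and the quantities $D$ and $Z_\ell$ become those of scale $1$. Hence $Z_\ell\lesssim D$, and the last display again gives $\Lambda\lesssim D$. Finally \eqref{side} follows from \eqref{c2}, and \eqref{prod} from \eqref{c3} and \eqref{rank}.
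\end{proof}

\subsection{Second step: recovering a function from its gauge transformation}
Fix a potential $u$ and write $\Gamma=\Gamma_u$. The operator $U^h$ is the propagator of $T_hu$. For $0<h\le1$ let
\[
\Omega_f(h)=h^{\frac12}\sum_N\min\Big(Nh,\frac1{Nh}\Big)^{\frac12}\|P_Nf\|_{L^2},
\]
and let $\|\cdot\|_*$ be the norm of $L^2((0,1),h^{-2}dh)$. By Plancherel's theorem and Schur's test,
\begin{equation}\label{Om}
\sum_N\|P_N\Delta_hf\|_{(1/N)}\lesssim\Omega_f(h),\qquad\|\Omega_f\|_*\lesssim\|f\|_{L^2}.
\end{equation}

\begin{lemma}\label{gam}
For $f\in\mathcal D$, $0<\ell,h\le1$ and $U'\in\{U,U^h\}$,
\begin{align}
\|\Gamma f\|_\HS&\lesssim\|f\|_{(\ell)},\label{g1}\\
\Big\|\int(U^h-U)^*fU'\,dy\Big\|_\HS&\lesssim\Omega_u(h)\|f\|_{(1)},\label{g2}\\
[\dx^{-1}f]_\ell&\lesssim\|\Gamma f\|_\HS+\eps^{\frac12}\|f\|_{(\ell)}.\label{g3}
\end{align}
\end{lemma}

\begin{proof}
Let $I$ contain $0$ and the $y$-support of $f$ in its interior. We test against finite sums $n$ of operators $\alpha\otimes\bar\beta$ with $\alpha,\beta\in H^\infty(\R)$. The operator $UnU^*$ solves \eqref{vn} with $F=0$, and $\operatorname{tr}(n\Gamma f)$ is the integral of $f$ against the diagonal of its kernel. So \eqref{g1} follows from $Z_\ell\lesssim\|n\|_\HS$.

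Let $m_\gamma\in C_c^\infty((0,\gamma))$ be nonnegative with integral $1$. The source $g(x)m_\gamma(z)$ is the operator $g\int m_\gamma(z)T_z\,dz$. For bounded $g$, it is uniformly bounded and tends strongly to $g$ as $\gamma\to0$.

For \eqref{g2}, put $A=U^hU^*-1$ and $p=U'nU^*$. The pairing with $n$ equals $\int\operatorname{tr}(fpA^*)\,dy$. We have
\[
i\dy A=H^hA-AH+\Delta_hu,\qquad A(0)=0 .
\]
Let $A_{N,\gamma}$ solve the same problem with source $(P_N\Delta_hu)(x)m_\gamma(z)$. By Duhamel's formula, $A=\sum_N\lim_{\gamma\to0}A_{N,\gamma}$. The limits are strong and bounded, and the sum converges in operator norm, uniformly on $I$. The diagonal of $pA_{N,\gamma}^*$ is the inner product of the rows of $p$ and $A_{N,\gamma}$. Hence \eqref{prod} gives
\[
\Big|\int\operatorname{tr}(fpA_{N,\gamma}^*)\,dy\Big|\lesssim\|f\|_{(1)}\|n\|_\HS\|P_N\Delta_hu\|_{(1/N)} .
\]
Since $p$ has finite rank, we may let $\gamma\to0$ and sum over $N$. This proves \eqref{g2}.

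In \eqref{g3} we may assume $\ell=1$, by rescaling $u$ and $f$ as in \eqref{scal}. Let $q_\gamma$ solve \eqref{vn} with $u_1=u_2=u$, with source $f(x)m_\gamma(z)$, and with zero datum at the left end of $I$. Its Hilbert--Schmidt norm at the right end is that of
\[
\int m_\gamma(z)\Big(\int U^*fU^z\,dy\Big)T_z\,dz .
\]
By the adjoint of \eqref{g2}, this norm is at most $\|\Gamma f\|_\HS+o(1)$. So \eqref{side} gives
\[
[Q_\gamma(\cdot,0)]+[Q_\gamma(\cdot,\gamma)]\lesssim\|\Gamma f\|_\HS+\eps^{\frac12}\|f\|_{(1)}+o(1).
\]
Integrate \eqref{Q} over $0<z<\gamma$. Since $Q_\gamma$ is bounded in $L^\infty_yL^2_{x,z}$, the integrals of $Q_\gamma$ and $WQ_\gamma$ tend to zero in $L^2$. Thus $2\dx(Q_\gamma(\cdot,0)-Q_\gamma(\cdot,\gamma))\to f$ in distributions. Lower semicontinuity of the $H^{-1,0}$ norm gives \eqref{g3}.
\end{proof}

We measure the gauge variable in the norm
\[
\|K\|_{\mathcal H}=\|K\|_\HS+\big\|\,\|K^h-K\|_\HS\big\|_* .
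\]

\begin{lemma}\label{equiv}
The map $v\mapsto\Gamma v_x$ extends continuously to $H^{1,0}$, and
\[
\|\Gamma v_x\|_{\mathcal H}\lesssim\|v\|_{H^{1,0}}\lesssim\|\Gamma v_x\|_{\mathcal H}+\|P_1v\|_{L^2}.
\]
\end{lemma}

\begin{proof}
By density, let $f=v_x\in\mathcal D$, with $\|f\|_{(1)}=1$. We have
\[
(\Gamma f)^h-\Gamma f=\Gamma\Delta_hf+\int(U^h-U)^*(T_hf)U^h\,dy+\int U^*(T_hf)(U^h-U)\,dy .
\]
By \eqref{g2} and \eqref{Om}, the Hilbert--Schmidt norms of the two integrals are $O(\eps)$ in $\|\cdot\|_*$. By \eqref{g1}, $\|\Gamma\Delta_hf\|_\HS\lesssim\Omega_f(h)$. The first inequality follows.

For the second, fix $L\ge4$ and put $f_h=\sum_{1/L\le Nh\le L}P_N\Delta_hf$. From \eqref{g1} and Schur's test,
\[
\big\|\,\|\Gamma(\Delta_hf-f_h)\|_\HS\big\|_*\lesssim L^{-\frac12},\qquad\big\|\,\|f_h\|_{(h)}\big\|_*\lesssim\log L .
\]
Where $\frac12\le h|\xi|\le1$, we have $|\widehat{f_h}|\sim|\widehat f|$. So $[\dx^{-1}f_h]_h^2\gtrsim h\iint_{1/2\le h|\xi|\le1}|\widehat f|^2$. Apply \eqref{g3} to $f_h$ with $\ell=h$, and take the norm $\|\cdot\|_*$. This gives
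\[
\|\mathbf 1_{|\xi|\ge1}\widehat f\|_{L^2}\lesssim\|\Gamma f\|_{\mathcal H}+\eps+L^{-\frac12}+\eps^{\frac12}\log L .
\]
On the other hand, $1\lesssim\|\mathbf 1_{|\xi|\ge1}\widehat f\|_{L^2}+\|P_1v\|_{L^2}$. We conclude by choosing $L$ large and then $\eps$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lip}]
By scaling, conservation of the $L^2$ norm and iteration, it suffices to take $K=\eps$ and to compare any two times $t,t'\in[0,1]$.

Let $v\in C([0,1];H^\infty)$ solve \eqref{adj}, and translate in $y$ as in Lemma~\ref{lax}(i). Then conjugation by $V(t)$ or $V(t)^*$ is bounded on $\mathcal H$, with an absolute constant. Apply Lemma~\ref{lax}(ii) to $\chi(y/n)$, where $\chi=1$ near $0$, and let $n\to\infty$. By Lemma~\ref{equiv}, $V(t)^*\Gamma_{u(t)}(v_x(t))V(t)$ is independent of $t$. For the low frequencies, Duhamel's formula and \eqref{dual} give
\[
\|P_1v(t)\|_{L^2}\lesssim\|v(t')\|_{L^2}+\eps\|v\|_{L^\infty_tH^{1,0}}.
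\]
Using both inequalities of Lemma~\ref{equiv} and absorbing the last term, we find
\begin{equation}\label{vb}
\|v\|_{L^\infty([0,1];H^{1,0})}\lesssim\|v(t')\|_{H^{1,0}}.
\end{equation}
Since $u$ itself solves \eqref{adj}, this proves \eqref{lip2}.

For $d=u^\dagger-u$ we have $\frac d{dt}\jb{d,v}=-3\jb{d^2,v_x}$. By \eqref{vb} and duality,
\begin{equation}\label{db}
\|d(t)\|_{H^{-1,0}}\le C_0\big(\|d(t')\|_{H^{-1,0}}+\|d\|_{L^\infty_tL^2}\|d\|_{L^\infty_{t,x,y}}\big),
\end{equation}
with $C_0$ absolute. Let $u^\theta$ be the smooth solution equal to $(1-\theta)u(t')+\theta u^\dagger(t')$ at time $t'$. Apply \eqref{db} to $u^{\theta'}-u^\theta$. Its $L^2$ norm is $O(|\theta'-\theta|)$. By interpolation with the bounds of Lemma~\ref{smooth}, its $L^\infty$ norm tends to zero with $|\theta'-\theta|$. The quadratic term is therefore $o(|\theta'-\theta|)$, uniformly for $\theta,\theta'\in[0,1]$. Summing over finer and finer partitions of $[0,1]$ gives \eqref{lip1}.
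\end{proof}

\begin{corollary}\label{flow}
Let $0\le s<1$. The smooth flow extends to a group $\Phi_t$ on $H^{s,0}$, and $u_0\mapsto\Phi_tu_0$ is continuous into $C([-T,T];H^{s,0})$. Its orbits are solutions, conserve the $L^2$ norm, and satisfy \eqref{lip1}. For $|t|\le T$,
\[
\|\Phi_tu_0\|_{H^{s,0}}\le C(s,T,\|u_0\|_{L^2})\|u_0\|_{H^{s,0}}.
\]
\end{corollary}

\begin{proof}
Compare the smooth solution $u$ with the one whose datum is $\sum_{M\le N}P_Mu_0$. Proposition~\ref{lip} gives
\[
\sup_{|t|\le T}\|P_Nu(t)\|_{L^2}\le C\sum_M\min\Big(\frac MN,\frac NM\Big)\|P_Mu_0\|_{L^2}.
\]
Schur's test gives the $H^{s,0}$ bound. If data in $\X$ converge in $H^{s,0}$, it also shows that the solutions have uniformly small high frequency tails. They are Cauchy in $C_tH^{-1,0}$, hence in $C_tH^{s,0}$. Since $\X$ is dense, all the assertions follow by passing to the limit.
\end{proof}

\section{Refined estimates for arbitrary solutions}\label{s4}

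In this section $\frac1{16}<s<1$ and $K>0$ are fixed. We consider all solutions, on any time interval, whose $L^\infty_tH^{s,0}$ norm is at most $K$. By \eqref{duh} and Fatou's lemma, this bound holds at every time. Constants may depend on $s$ and $K$, but not on the solution. We write $u_N=P_Nu$. This function is continuous in $L^2$, by \eqref{dual}.

\begin{proposition}\label{ref}
If $|I|\le N^{-1}$, then $\|u_N\|_{Y(I)}\lesssim N^{-s+}$.
\end{proposition}

\begin{proof}
Test the increments in the definition of $Y(I)$ against functions $\phi_k$ with $\sum\|\phi_k\|_{L^2}^2=1$. The function $\sum\mathbf 1_{[t_{k-1},t_k)}S(t)\phi_k$ has bounded $Y(I)$ norm. So Duhamel's formula gives
\begin{equation}\label{test}
\|u_N\|_{Y(I)}\lesssim N^{-s}+\sum_{N_1\le N_2}\mathcal I_{N_1,N_2},\qquad
\mathcal I_{N_1,N_2}=N\sup_v\Big|\int_{I\times\R^2}u_{N_1}u_{N_2}v\Big|,
\end{equation}
where $v$ has frequency $N$ and $\|v\|_{Y(I)}\le1$. Only $N_2\gtrsim N$ contributes.

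Call $\delta\ge1$ \emph{admissible} if $\|u_N\|_{Y(I)}\lesssim N^{-s+}$ for all our solutions, all $N$ and all $|I|\le N^{-\delta}$. By \eqref{Ta} and \eqref{test}, $\delta=2$ is admissible. By subdivision of intervals, the infimum $\delta$ of the admissible numbers is admissible. Suppose that $\delta>1$. We obtain a contradiction by showing that $\delta-\gamma$ is admissible for small $\gamma>0$. Let $|I|\le N^{-\delta+\gamma}$. We may assume that $N$ is large.

\textbf{Case 1: $N_2\le8N$ and $N_1\le N^{2\gamma}$.} Here $|I|\le N_1^{-2}$, so $\|u_{N_1}\|_{Y(I)}\lesssim1$. By \eqref{Tb},
\[
\mathcal I_{N_1,N_2}\lesssim N^{\frac12(1-\delta+3\gamma)}N^{-s+}\le N^{-s+},
\]
provided that $3\gamma\le\delta-1$.

\textbf{Case 2: $N_2\le8N$ and $N_1>N^{2\gamma}$.} Cut $I$ into $O(N^\gamma)$ intervals of length at most $(8N)^{-\delta}$. By \eqref{Tc}, $\mathcal I_{N_1,N_2}\lesssim N^\gamma N_1^{-1/2}N^{-s+}\le N^{-s+}$.

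These two cases contain $O(\log N)$ terms.

\textbf{Case 3: $N_2>8N$.} Then $N_1\sim N_2=N^b$ with $b>1$. We can apply \eqref{Ta} on $I$. We can also cut $I$ into $O(N^{(b-1)\delta+\gamma})$ intervals of length at most $N_2^{-\delta}$ and apply \eqref{Tc}. The two bounds are
\[
\mathcal I_{N_1,N_2}\lesssim N^{-s+\gamma+E_1}N^{0+},\qquad\mathcal I_{N_1,N_2}\lesssim N^{-s+\gamma+E_2}N_2^{0+},
\]
where
\[
E_1=1+s-\tfrac\delta2-2sb,\qquad E_2=\tfrac12+s+(b-1)\delta-(1+2s)b .
\]
For $b\ge2/s$ we have $E_1\le-sb$, so these terms sum to $O(N^{-s-1})$. For the other terms we use the identity
\begin{equation}\label{quad}
2(b-1)E_1+E_2=-4sb^2+(1+4s)b-\big(\tfrac32+s\big).
\end{equation}
The right-hand side has discriminant $1-16s<0$, so it is negative for every $b$. By compactness there is $c>0$ with $\min(E_1,E_2)\le-c$ for $1\le b\le2/s$. If $\gamma<c$, each of these $O(\log N)$ terms is $O(N^{-s})$.

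Thus $\delta-\gamma$ is admissible, a contradiction. Hence $\delta=1$.
\end{proof}

\begin{proposition}\label{short}
Let $u,u^\dagger$ be two such solutions on $[0,\tau]$, with the same datum. If $\tau$ is small in terms of $s$ and $K$, then
\[
\|u(\tau)-u^\dagger(\tau)\|_{H^{-1,0}}\lesssim\tau^{1+\frac s3}.
\]
\end{proposition}

\begin{proof}
Put $I=[0,\tau]$, $d=u-u^\dagger$ and $w=u+u^\dagger$. Define $N_0$ by $\tau=N_0^{-1-s/2}$, and set
\[
D=\sup_{N\le N_0}N^{-1}\|d_N\|_{Y(I)}<\infty .
\]
Since $d=\J(wd)$, we have, as in \eqref{test},
\[
N^{-1}\|d_N\|_{Y(I)}\lesssim\sum_{N_1,N_2}\sup_v\Big|\int_{I\times\R^2}w_{N_1}d_{N_2}v\Big| .
\]
Let $N\le N_0$ and $N_*=\max(N,N_1,N_2)$.

If $N_*\le N_0$, then $\tau\le N_*^{-1}$. By Proposition~\ref{ref} and the geometric mean of \eqref{Tb} and \eqref{Tc}, the term is $\lesssim\tau^{1/4}N_*^{-3/4+}N_2D$. The sum of these terms is $\lesssim N_0^{-s/8+}D$.

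If $N_*>N_0$, then $N_*=\max(N_1,N_2)$. Cut $I$ into $O(1+\tau N_*)$ intervals of length at most $N_*^{-1}$. By \eqref{Tc} and Proposition~\ref{ref}, the term is $\lesssim(N_*^{-1}+\tau)N_*^{-s+}$. The sum of these terms is $\lesssim N_0^{-1-s+}$.

For large $N_0$ we absorb the first sum and get $D\lesssim N_0^{-1-s+}$. For $N>N_0$ we simply use $N^{-1}\|d_N(\tau)\|_{L^2}\lesssim N^{-1-s}$. Therefore $\|d(\tau)\|_{H^{-1,0}}\lesssim N_0^{-1-s+}$. This suffices, because $(1+s)/(1+\frac s2)>1+\frac s3$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{s5}

First let $\frac1{16}<s<1$. Existence and continuous dependence are contained in Corollary~\ref{flow}. Let $u\in L^\infty([0,T];H^{s,0})$ be any solution with datum $u_0$. Fix $t\in(0,T]$, and put $\tau=t/n$ and $t_j=j\tau$.

On $[t_j,t_{j+1}]$, the functions $u$ and $\Phi_{\cdot-t_j}u(t_j)$ are solutions with the same datum. They are bounded in $H^{s,0}$, uniformly in $j$ and $n$. The group property, \eqref{lip1} and Proposition~\ref{short} give
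\begin{align*}
\|u(t)-\Phi_tu_0\|_{H^{-1,0}}
&\le\sum_{j=0}^{n-1}\big\|\Phi_{t-t_{j+1}}u(t_{j+1})-\Phi_{t-t_{j+1}}\Phi_\tau u(t_j)\big\|_{H^{-1,0}}\\
&\lesssim\sum_{j=0}^{n-1}\|u(t_{j+1})-\Phi_\tau u(t_j)\|_{H^{-1,0}}\lesssim n\tau^{1+\frac s3}.
\end{align*}
Letting $n\to\infty$, we obtain $u(t)=\Phi_tu_0$.

Now let $s\ge1$. Uniqueness follows from the previous case. By \cite{GM}, the equation is locally well-posed in $H^{s,0}$, with an existence time that depends only on the $H^{7/8,0}$ norm of the datum. The local solution coincides with $\Phi_tu_0$, so this norm stays bounded on bounded time intervals. The solution is therefore global, and continuous dependence follows by iteration. \qed

\section{Proof of Theorem~\ref{thm2}}\label{s6}

We work on $[0,1]\times\R^2$. Let $f^\sharp(x,y)=\operatorname{ess\,sup}_{|h|\le1}|f(x+h,y)|$. For $p=1,2$, put $|f|_p=\sup_t\|f(t)^\sharp\|_{L^p}$, and let $L_p(f)$ be the best constant in
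\[
\big\|\big(f(t,\cdot+\zeta)-f(t',\cdot)\big)^\sharp\big\|_{L^p}\le L_p(f)\big(|t-t'|^{\frac12}+|\zeta|\big),\qquad\zeta\in\R^2 .
\]
We have $|f|_2\lesssim\|f\|_{L^\infty_tH^{1,0}}$, and
\[
|fg|_1\le|f|_2|g|_2,\qquad L_1(fg)\le L_2(f)|g|_2+|f|_2L_2(g).
\]
Fix $u_0\in\X$. A \emph{pair} consists of real functions $u,R$ such that
\[
u=S(t)u_0+\J(u^2+R),\qquad R(0)=0,
\]
and such that $|u|_2$, $|R|_1$ and $L(u,R):=L_2(u)+L_1(R)$ are finite. The square of a perturbation can only replace a nonnegative error $R$. So each stage of the construction has two steps.

\subsection{Correcting the sign of the error}

\begin{lemma}\label{sign}
There is $\eps_1\in(0,1)$ with the following property. For every pair with $|u|_2+|R|_1\le\eps_1$, there is a pair $(u',R')$ with $R'\ge0$ and
\[
|u'-u|_2+|R'|_1\lesssim|R|_1,\qquad L(u',R')\lesssim1+L(u,R).
\]
If $R\not\equiv0$, then $R'\not\equiv0$.
\end{lemma}

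\begin{proof}
Choose a Schwartz function $k\ge0$ on $\R$ with $k\ge1$ on $[-1,1]$ and $\widehat k$ supported in $[-1,1]$. Put $\mathcal Mf=k*_xf^\sharp$. Then $\mathcal Mf\ge2|f|$ and $|\mathcal Mf-\mathcal Mg|_1\lesssim|f-g|_1$. Since $\mathcal Mf$ has frequencies $|\xi|\le1$, \eqref{dual} gives
\[
|\J\mathcal Mf-\J\mathcal Mg|_2\lesssim|f-g|_1 .
\]
For small $\eps_1$, the contraction principle therefore solves
\[
r=\J\mathcal Mf,\qquad f=R-2ur-r^2,
\]
with $|r|_2\lesssim|R|_1$. Set $u'=u+r$ and $R'=f+\mathcal Mf\ge|f|$. Then $u'^2+R'=u^2+R+\mathcal Mf$, so the equation for a pair holds. If $R'\equiv0$, then $f$, $r$ and $R$ vanish.

It remains to show that $L_2(r)\lesssim\Lambda:=1+L(u,R)$. The fixed point depends on $(u,R)$ in a Lipschitz way and commutes with spatial translations. This bounds the spatial increments of $r$, and then those of $\mathcal Mf$. By \eqref{dual}, $\|\dx^{-1}r\|_{L^\infty_tH^1}\lesssim\Lambda$. For $|\xi|\le1$ we have $|\xi||e^{i\tau\omega}-1|\lesssim\tau^{1/2}\jb\eta$. Hence $\|(S(\tau)-1)r(t)\|_{L^2}\lesssim\tau^{1/2}\Lambda$. Finally $\|r(t+\tau)-S(\tau)r(t)\|_{L^2}\lesssim\tau^{1/2}$, again by \eqref{dual}.
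\end{proof}

\subsection{Reducing the error}

\begin{lemma}\label{osc}
There is an absolute constant $C_1\ge1$ with the following property. Let $\Lambda\ge2$, and let $(u,R)$ be a pair with $R\ge0$, $|u|_2,|R|_1\le1$ and $L(u,R)\le\Lambda$. Then there is a pair $(u',R')$ with
\[
|u'-u|_2\lesssim|R|_1^{\frac12}+\Lambda^{-1},\qquad|R'|_1+\|u'-u\|_{L^\infty_tH^{-2}}\lesssim\Lambda^{-1},\qquad L(u',R')\lesssim\Lambda^{C_1}.
\]
\end{lemma}

\begin{proof}
\emph{The amplitude.} Put $\lambda=\Lambda^6$, and extend $R$ by zero to $t<0$. Let $\varphi\in C_c^\infty((0,1)^3)$ be nonnegative with integral $1$, and let $\varphi_\lambda=\lambda^3\varphi(\lambda\,\cdot)$. Define
\[
b=\varphi_\lambda*\sqrt R,\qquad a=\varphi_\lambda*a_0,\qquad a_0=(\sqrt R-\lambda^{-3})_+ .
\]
The functions $a,b$ are smooth and vanish for $t\le0$. For space-time derivatives $\partial^\alpha$ we have $|\partial^\alpha a|_2+|\partial^\alpha b|_2\lesssim\lambda^{|\alpha|}$ and $\|\partial^\alpha(b-a)\|_{L^\infty}\lesssim\lambda^{|\alpha|-3}$. Also $a_0\le\lambda^3R$, so $|\partial^\alpha a|_1\lesssim\lambda^{|\alpha|+3}$. The inequality $|\sqrt x-\sqrt{x'}|^2\le|x-x'|$ gives $|b-\sqrt R|_2^2\lesssim\Lambda\lambda^{-1/2}$. Thus
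\begin{equation}\label{o1}
|R-b^2|_1\lesssim\Lambda^{-1},\qquad\|b^2-a^2\|_{L^\infty_tH^2}\lesssim\lambda^{-1}.
\end{equation}

\emph{The profile.} Let $g$ be the $1$-periodization of a fixed bump rescaled to width $\lambda^{-12}$, normalized by $\int_0^1g^2=1$. Then $\int_0^1|g|\lesssim\lambda^{-6}$. For a large number $N$, set
\[
g_*=g(\lambda(y+6Nt)),\qquad\phi=ag_*,\qquad\theta=Nx+N^2y+4N^3t .
\]
By Jensen's inequality, $((\partial^\alpha a)^\sharp)^p$ is bounded by $C\lambda^{p|\alpha|}$ times an average of $(a_0^\sharp)^p$ over a cube of side $1/\lambda$. This side is the period of $g_*$ in $y$. Fubini's theorem then gives
\begin{equation}\label{o2}
|\phi|_2\lesssim|R|_1^{\frac12},\qquad|g_*\partial^\alpha a|_1\lesssim\lambda^{|\alpha|-3}.
\end{equation}

\emph{The principal perturbation.} Let $\Box=\dt\dx+\dx^4-3\dy^2$, and put
\[
W=-\sqrt2\,N^{-2}\phi\cos\theta+\tfrac14N^{-4}\phi^2\cos2\theta,\qquad w=\dx^2W .
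\]
Since $(\dt+\A)w=\dx\Box W$ and $w(0)=0$, we have $w=\J(\frac13\Box W)$. Direct computation gives $\Box e^{2i\theta}=12N^4e^{2i\theta}$ and
\[
e^{-i\theta}\Box(e^{i\theta}\phi)=iN(\phi_t-6N\phi_y)-6N^2\phi_{xx}+4iN\phi_{xxx}+\Box\phi .
\]
The terms of order $N^3$ have cancelled, because $\partial_\xi\omega(N,N^2)=0$. Moreover $\phi_t-6N\phi_y=(a_t-6Na_y)g_*$. A spatial derivative of $\phi$ costs a power of $\lambda$, and a time derivative costs an additional factor $N$. Hence
\begin{align*}
w&=\sqrt2\,\phi\cos\theta+e_1,\\
\tfrac13\Box W&=2\sqrt2\,g_*\operatorname{Re}\big(e^{i\theta}(ia_y+a_{xx})\big)+\phi^2\cos2\theta+e_2,
\end{align*}
where $|e_j|_1+|e_j|_2\lesssim\lambda^C/N$ with $C$ absolute. We take $N$ to be a sufficiently large fixed power of $\lambda$. Then \eqref{o2} gives
\begin{equation}\label{o3}
|w|_2\lesssim|R|_1^{\frac12}+\lambda^{-1},\qquad|w|_1\lesssim\lambda^{-3},\qquad\big|\tfrac13\Box W-w^2+\phi^2\big|_1+\|w\|_{L^\infty_tH^{-2}}\lesssim\lambda^{-1}.
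\end{equation}
Let $u_\lambda$ be a spatial mollification of $u$ at scale $1/\lambda$. Then $|u-u_\lambda|_2\lesssim\Lambda/\lambda$ and $\|u_\lambda\|_{L^\infty}\lesssim\lambda$. Therefore
\begin{equation}\label{o4}
|uw|_1\lesssim\Lambda\lambda^{-1}+\lambda^{-2}.
\end{equation}

\emph{The corrector.} Put $r=\J(\phi^2-b^2)$. Let $G$ be the periodic primitive of $g^2-1$ with $G(0)=0$, and set
\[
G_*=\frac{G(\lambda(y+6Nt))}{6N\lambda}.
\]
Then $\phi^2-b^2=\dt(a^2G_*)-(a^2)_tG_*+(a^2-b^2)$. Integration by parts in time gives
\[
\J\dt(a^2G_*)=3\dx(a^2G_*)-3\int_0^tS(t-t')(\dx^4-3\dy^2)(a^2G_*)\,dt' .
\]
The terms containing $G_*$ thus contribute $O(\lambda^C/N)$ to $\|r\|_{L^\infty_tH^1}$. With \eqref{o1} and our choice of $N$,
\begin{equation}\label{o5}
|r|_2\lesssim\|r\|_{L^\infty_tH^1}\lesssim\lambda^{-1}.
\end{equation}

\emph{The new pair.} Set $u'=u+w+r$ and
\[
R'=(R-b^2)+\big(\tfrac13\Box W-w^2+\phi^2\big)-2uw-r(2u+2w+r).
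\]
Then $u'^2+R'=u^2+R+\frac13\Box W+\phi^2-b^2$, so the equation for a pair holds, and $R'(0)=0$. The first two bounds of the lemma follow from \eqref{o1} and \eqref{o3}--\eqref{o5}.

The first space-time derivatives of $b,\phi,w$ in $|\cdot|_2$, and those of $\Box W$ in $|\cdot|_1$, are bounded by a fixed power of $\lambda$. The same is true of $r$, because $\A\dx$ is a differential operator. The product rule for $L_1$ gives the last bound.
\end{proof}

\subsection{The iteration}
Let $\bar u$ be the smooth solution with datum $u_0$. After the scaling \eqref{scal}, we may assume that $|\bar u|_2$ is as small as we like. Take a small nonzero real $W\in C_c^\infty((0,1)\times\R^2)$. Then
\[
\big(\bar u+W_{xx},\ \tfrac13\Box W-2\bar uW_{xx}-W_{xx}^2\big)
\]
is a pair. Its error is not zero, because smooth solutions are unique. Lemma~\ref{sign} turns it into a pair $(u^0,R^0)$ with $R^0\ge0$, $R^0\not\equiv0$ and $|u^0|_2+|R^0|_1^{1/2}\ll\eps_1$. Since $R^0$ is integrable, $\dx R^0\not\equiv0$. So $u^0$ is not a solution.

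Let $\Lambda_0\ge L(u^0,R^0)$ be large, and put $\Lambda_{j+1}=\Lambda_j^{C_2}$, where $C_2=C_1+1$. Given $(u^j,R^j)$, apply Lemma~\ref{osc} with $\Lambda=\Lambda_j$, and then Lemma~\ref{sign}. By induction we obtain pairs with $R^j\ge0$, $L(u^j,R^j)\le\Lambda_j$ and
\[
|R^{j+1}|_1+\|u^{j+1}-u^j\|_{L^\infty_tH^{-2}}\lesssim\Lambda_j^{-1},\qquad|u^{j+1}-u^j|_2\lesssim|R^j|_1^{\frac12}+\Lambda_j^{-1}.
\]
The increments add up to $O(|R^0|_1^{1/2}+\Lambda_0^{-1/2})$ in $|\cdot|_2$. Hence the smallness assumptions of both lemmas hold at every stage.

For $j\ge1$, the increment $u^{j+1}-u^j$ is $O(\Lambda_{j-1}^{-1/2})$ in $C_tL^2$ and $O(\Lambda_{j-1}^{C_2^2})$ in $L^\infty_tH^1$. Fix $0<s_0<(1+2C_2^2)^{-1}$. By interpolation, $u^j$ converges in $C([0,1];H^{s_0})$. Since $R^j\to0$ in $L^\infty_tL^1$, the limit is a solution with datum $u_0$.

This solution lies within $O(\Lambda_0^{-1})$ of $u^0$ in $L^\infty_tH^{-2}$. The function $u^0$ is not a solution, and $\Lambda_0$ can be arbitrarily large. So we obtain infinitely many distinct solutions. We continue them to $t<0$ and $t>1$ by Corollary~\ref{flow}, and undo the scaling. \qed

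\end{document}
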